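# K-stability of Mukai manifolds of genus 10

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over ℂ. Xu and Zhuang ask for a proof that every smooth Fano threefold of Picard rank one is K-semistable [XZ, Problem 10]. They record that two families remain: No. 1.9, of degree 18, and No. 1.10, of degree 22.

Abban and Zhuang proved K-stability outside these two families, apart from the classical K-polystable examples ℙ³, the quadric and V₅ [AZ2, Theorem C]. In degree 18 the general member was known to be K-stable [A+]. We settle the whole family.

**Theorem A.** *Every smooth prime Fano threefold of genus 10 (degree 18) is K-stable.*

Hence every smooth Fano threefold of Picard rank one and degree other than 22 is Kähler–Einstein. We do not treat degree 22.

We also solve the Calabi problem for Fano–Mukai fourfolds of genus 10. Their connected automorphism groups are 𝔾ₘ² (a one-parameter family), GL₂ (one fourfold) and 𝔾ₐ×𝔾ₘ (one fourfold) [PZ]. Here I know of no earlier result beyond Matsushima's obstruction.

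**Theorem B.** *Every smooth Fano–Mukai fourfold V of genus 10 is K-semistable. It is K-polystable if and only if Aut⁰(V) ≠ 𝔾ₐ×𝔾ₘ.*

Our starting point is Zaidenberg's paper [Za]. These manifolds are linear sections of the adjoint variety of G₂. The central Weyl involution preserves every hyperplane section defined by the Cartan subalgebra, and other sections can be studied by specializing to such symmetric ones.

For Theorem B, the involution excludes invariant points and curves. For Theorem A, we specialize separately at each point. In the hardest case the limit is a section of one of the symmetric fourfolds.

Our estimates use barycenters of Okounkov bodies, following Abban–Zhuang [AZ1, AZ2] and Campo–Fujita–Sano–Tasin [CFST].

## 2. The adjoint variety

Let Ω ⊂ ℙ(𝔤₂) = ℙ¹³ be the adjoint variety and H the hyperplane class. Our threefolds and fourfolds are transverse linear sections of Ω, of degree 18 [Mu, BKM].

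The open cell centered at a point o ∈ Ω is ℂ⁵, with coordinates x = (x₁,…,x₄) and z, where x is a binary cubic. It is embedded using the covariants of x (see [LM]), by the functions 1, x₁,…,x₄, z, q₄, q₅, q₆, c₆,…,c₁₀. Writing ζ = z+q₅ and η = z−q₅, these are

$$q_4=x_1x_3-x_2^2,\qquad q_5=x_1x_4-x_2x_3,\qquad q_6=x_2x_4-x_3^2,$$

$$c_6=x_1\zeta-2x_2q_4,\qquad c_7=x_2\zeta-2x_3q_4,$$

$$c_8=x_3\eta+2x_2q_6,\qquad c_9=x_4\eta+2x_3q_6,\qquad c_{10}=\zeta\eta+4q_4q_6 .$$

Thus (c₆,…,c₉) = zx+J(x), where J is the cubic covariant, and c₁₀ is z² minus the discriminant. The qᵢ cut out a twisted cubic C ⊂ ℙ³, which parametrizes the lines through o. A subgroup GL₂ fixes o and acts naturally on C.

These coordinates are eigenvectors of a maximal torus T. Their subscripts are the weights of a cocharacter ρ, for which 1 has weight 0 and z has weight 5. The fixed points of T, and of ρ, are the six coordinate points o, [x₁], [x₄], [c₆], [c₉], [c₁₀]. They correspond to the long roots. The central Weyl involution τ acts on Lie(T) by −1.

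Let ℓ be the x₁-axis and put u = x₁. Then

$$N^\vee_{\ell/\Omega}(1)=\mathcal O\,dx_2\oplus\mathcal O(1)\,dx_3\oplus\mathcal O(1)\,dx_4\oplus\mathcal O(1)\,d\zeta. \tag{1}$$

Along ℓ we have dq₄ = u dx₃, dq₅ = u dx₄ and dc₆ = u dζ. The sections q₆, c₇,…,c₁₀ vanish doubly on ℓ.

## 3. Two lemmas

For a divisorial valuation v, let A(v) be its log discrepancy and S(v) its expected vanishing order with respect to H. Let δₒ be the infimum of A/S over valuations whose center contains o. By the Fujita–Li criterion [Fu, Li], Theorem A follows if δₒ > 1 for every o.

Choose local coordinates u, y, w at o. An *order* selects the initial monomial of a power series by minimizing several nonnegative weights in succession. It defines an Okounkov body Δ, with barycenter b = (b_u, b_y, b_w).

We identify a monomial with its exponent (e_u, e_y, e_w). **Areas and volumes are normalized so that a unimodular simplex has measure 1.** Thus vol Δ = 18.

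**Lemma 1.** *Each of the following implies δₒ > 1.*

*(a) All three coordinates of b are less than 1.*

*(b) The first two weights span the plane ⟨(0,1,2), (2,k,0)⟩, where k ∈ {1,2}, and*

$$b_u<1,\quad b_w<1,\quad b_y<2,\quad b'_y<1,\quad b_y+2b_w<3,\quad 2b_u+kb_y<2+k.$$

*Here (Δ, b) is obtained by finally minimizing e_w, and (Δ′, b′) by finally minimizing e_y.*

*Proof.* Given v, choose a basis of H⁰(mH) compatible with both v and the order [AZ1, Lemma 3.1]. Its basis type divisor Dₘ satisfies v(Dₘ) → S(v). Passing to an initial form does not increase the log canonical threshold. The initial exponent of Dₘ tends to b, which proves (a).

In (b), use only the first two weights. The initial divisor is

$$a\{u=0\}+e\{y=0\}+c\{w=0\}+\textstyle\sum_i e_i\{y^2=\lambda_iu^kw\},$$

with distinct λᵢ ≠ 0. We have a → b_u, c → b_w and e+2Σeᵢ → b_y. Also limsup e ≤ b′_y, because a homogeneous basis adapted to the second order maximizes the total vanishing along y = 0.

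Subdivide the octant along the given plane. On the resulting toric variety, y²/(uᵏw) is a morphism to ℙ¹. The toric boundary plus any distinct fibers over ℂ* is log canonical. It therefore suffices to test the displayed components and the two exceptional rays, which is what the inequalities do. ∎

**Lemma 2.** *Let θ be a primitive integral linear form, and suppose Δ∩{θ=c} has area at least σ. Let P ⊂ Δ∩{θ≤c} have volume V, and put I = ∫_P(c−θ). Then*

$$\theta(b)\le c+\frac1{18}\Big(\frac{(18-V)^2}{4\sigma}-I\Big).$$

*In particular, if the face eᵢ = 0 has area at least σ, then bᵢ ≤ 9/(2σ). So area at least 5 gives bᵢ < 1.*

*Proof.* The square root of the slice area is concave, by Brunn–Minkowski. So the moment of θ−c on Δ∩{θ≥c} is at most that of a cone with the same base and volume. This is at most (18−V)²/(4σ). The rest of Δ contributes at most −I. ∎

## 4. Proof of Theorem B

Write V = Ω∩h^⊥, so that −K_V = 2H. First let h ∈ Lie(T). The reductive group G = ⟨T,τ⟩ acts on V. By [Zh, Corollary 4.14], it suffices to show 2S(E) < A(E) for every G-invariant prime divisor E over V.

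If E lies on V, then S(E) ≤ 1/5, since Pic V = ℤH. So assume its center Z has dimension at most 2.

**Z is a surface of degree n ≥ 6.** The vertices of its weight polygon are long roots, and τ makes the polygon centrally symmetric. If it were a segment, then up to the Weyl group Z would be the closure of the z-axis. But smoothness at o puts the equation of V in the form z = γq₅, so V does not contain this axis.

Hence Z is a toric surface whose polygon is the hexagon or a rectangle. The hexagon gives degree at least 6. Up to the Weyl group, the rectangle has an edge from [x₁] to [x₄]. The corresponding curve is the twisted cubic, so the degree is again at least 6.

**Reduction to a surface.** Let Σ be the intersection of V with two generic hyperplanes, over their field of definition K. It is a K3 surface with geometric Picard group ℤH, by Noether–Lefschetz. The divisor E induces a divisor E_Σ with the same log discrepancy, centered at the closed point P = Z∩Σ of degree n.

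Filter H⁰(V,mH) by the monomials in the two equations. The graded pieces are H⁰(Σ,(m−i−j)H), and vanishing orders do not decrease under restriction. The mean of (m−i−j)/m tends to 3/5. Thus S(E) ≤ (3/5)S(E_Σ).

**The estimate on Σ.** An integral curve in |kH| on the geometric surface satisfies Σmᵢ(mᵢ−1) ≤ 18k²+2. Since

$$(14k+1)(14k-5)/6>18k^2+2,$$

any six of its multiplicities sum to at most 14k. By averaging, its multiplicities at the n points sum to at most 7nk/3. So the Seshadri constant at P is at least ε = 54/(7n).

Take a degree-first order at P. The graded pieces have dimension at most n over K. Some piece has dimension n, because K(P) is the residue field. Multiplying by it shows that asymptotically all do. So the exponents equidistribute on a polygon of area 18/n.

This polygon contains (0,0), (ε,0) and (0,ε). The planar cone comparison bounds both coordinates of its barycenter by (18/n)/(3ε) = 7/9. The proof of Lemma 1(a) now gives

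$$2S(E)\le 2\cdot\tfrac35\cdot\tfrac79\,A(E)=\tfrac{14}{15}A(E).$$

Thus V is K-polystable whenever h is semisimple.

The only other smooth section has Aut⁰ = 𝔾ₐ×𝔾ₘ, and it specializes isotrivially to the GL₂ fourfold [Za, §3.3]. It is K-semistable by openness [BLX], and it is not K-polystable by Matsushima's theorem. ∎

## 5. Proof of Theorem A

Let o ∈ X = Ω∩{f₁=f₂=0}. Whenever ℓ ⊂ X, smoothness gives:

**(T)** The sections df₁, df₂ of (1) are independent at every point of ℓ, including u = ∞.

The space ℙ(TₒX∩{z=0}) is a line L or a plane Π in ℙ³. In the plane case we may take

$$f_2=z-Q+(\text{a combination of }c_6,\dots,c_{10}),\qquad Q=\beta q_4+\gamma q_5+\epsilon q_6 .$$

If ℓ ⊂ X, then

$$(\beta,\gamma)\ne(0,-1), \tag{2}$$

since otherwise df₂ = (1+κu)dζ has a zero on ℓ.

Up to GL₂, the following cases are exhaustive.

| Position relative to C | Section |
|---|---|
| L misses C | 5.1 |
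| L meets C and is not tangent | 5.2 |
| Π is transverse, or Π = {x₃=0} and γ ≠ −1 | 5.3 |
| L = {x₃=x₄=0}, or Π = {x₃=0} and γ = −1 | 5.4 |
| Π = {x₄=0} | 5.5, 5.6 |

### 5.1. L misses C

Write L = {l₁=l₂=0}. Take linear coordinates u, y on L, put w = z, and use the weights (2,2,3). On X we have lᵢ(x) = κᵢz plus terms of higher weight. So c₁₀ has initial form w², and lᵢ(c₆,…,c₉)−κᵢc₁₀ has initial form gᵢ = lᵢ(J)|_L.

For x ∉ C, the points x and J(x) span a line meeting C. It suffices to check this on the orbit representatives (1,0,0,1) and (0,1,0,0). Hence the binary cubics g₁, g₂ have no common zero, and ℂ[u,y] is finite over ℂ[g₁,g₂].

It follows that Δ contains the simplex with vertices 1, u³, y³, w². This simplex has volume 18, so b = (3/4, 3/4, 1/2). Lemma 1(a) applies.

### 5.2. L meets C and is not tangent

We may assume that ℓ ⊂ X and that some fᵢ involves x₂. By (1), the globally generated bundle N^∨_{ℓ/X}(1) of degree 3 has no trivial quotient. It is therefore 𝒪(1)⊕𝒪(2).

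Choose linear forms y, w vanishing on ℓ whose differentials are the constant sections of these two summands. Minimize first t = e_y+e_w, then e_u, then e_w. The slice Δₜ lies in

$$K_t=\{0\le e_w\le t,\ \ 0\le e_u\le 1+e_w\}.$$

We use Iskovskikh's double projection [IP, §4.3]. Let F be the exceptional divisor of the blow-up of ℓ. Then H−F is nef. After a flop, |H−2F| realizes the threefold as the blow-up of a smooth quadric along a smooth irreducible curve Γ of degree 7 and genus 2. The exceptional divisor is D ∼ 2H−5F.

Computing volumes, the area of Δₜ is

$$\sigma(t)=t^2+2t\quad(0\le t\le1),\qquad \sigma(1+s)=3+4s-3s^2\quad(0\le s\le1).$$

The part t ≥ 2 is a cone over Δ₂. Its apex is half the initial exponent of D, at t = 5/2. We have ∫σ dt = 6, and this cone contributes 2/3.

**The coordinate y.** Integrate over Kₜ for t ≤ 2, and use e_y ≤ t on the cone:

$$6b_y\le\int_0^2(t^2+t^3/3)\,dt+\tfrac23\cdot\tfrac{17}8=\tfrac{65}{12}<6.$$

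**The coordinate w.** For t ≤ 1 the moment is t²+2t³/3. For t = 1+s, the inequality e_w ≤ s+(e_w−s)₊ bounds the moment by sσ+s+5/3. In particular the mean on Δ₂ is at most 5/3. Hence

$$6b_w\le\tfrac12+\tfrac{17}4+\tfrac23\big(\tfrac34\cdot\tfrac53+\tfrac14\cdot\tfrac52\big)=6.$$

Equality would force Δ₁₊ₛ = K₁₊ₛ∩{e_w≥s} for almost all s. That region has area 3+2s, which is not σ(1+s). So b_w < 1.

**The coordinate u.** The sections c₇,…,c₁₀ vanish doubly on ℓ. Their quadratic terms zx₂, zx₃, zx₄, z² span a two-dimensional space on TₒX. This has two consequences.

First, |H−2F| maps the fiber of F over o onto a line or a conic. So D does not contain this fiber, and the apex has e_u = 0.

Second, the edge e_u = 0 of Δₜ has length at least 1 for t = 2, and hence for 1 ≤ t ≤ 2.

The length of Δₜ∩{e_u=a} is concave on its support and at most N−a, where N = 2+s. Compare it with the piecewise linear function through (0,1), (a₀,N−a₀) and (N,0). The areas agree for a₀ = (1+4s²)/(1+s). The difference changes sign at most once, from positive to negative. So the moment of e_u is at most

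$$\tfrac13\Big((2+s)^3-\frac{(1+4s^2)^2}{1+s}\Big).$$

The mean on Δ₂ is thus at most 29/24. By Cauchy–Schwarz, the integral of the fraction over [0,1] is at least 98/27. Therefore

$$6b_u\le\tfrac{11}{12}+\tfrac13\big(\tfrac{65}4-\tfrac{98}{27}\big)+\tfrac{29}{48}<6,$$

and Lemma 1(a) applies.

### 5.3. Π is transverse, or Π = {x₃=0} and γ ≠ −1

We first minimize the total degree t. Let R′ be the algebra generated by the fourteen coordinates, restricted to Π with z replaced by Q. It is contained in the algebra of initial forms.

The quartic c₁₀ is nonzero, since the discriminant is not a square on Π. As in 5.1, the cubics Qx+J(x) have no base point outside C.

Move a point of Π∩C to (1,0,0,0), and let n ≤ 2 be the intersection multiplicity there. On the chart x₁ = 1 we have q₆ = x₂q₅−x₃q₄ and

$$c_7=x_2c_6-2q_4^2,\qquad c_8=x_3c_6-2q_4q_5,$$

$$c_9=x_4c_6-2q_5^2+2q_4q_6,\qquad c_{10}=(\eta+2x_2q_4)c_6-4q_4^3.$$

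The linear part of c₆ is βx₃+(γ+1)x₄. It is nonzero on Π, by (2) if n = 1 and by hypothesis if n = 2.

In local coordinates (ξ,c₆) on Π, we thus have (q₄,q₅) = (ξⁿ,c₆). The base ideal of the cubics is (ξ²ⁿ,c₆). For the monomial valuation with ν(ξ) = 1/n and ν(c₆) = 2, the identities show:

$$\text{every generator of degree } t \text{ has } \nu\ge t-1. \tag{3}$$

The base multiplicities add up to 6, so the moving part of the cubics has self-intersection 3. The slices of the Okounkov body of R′ therefore have area at least

- t² for 0 ≤ t ≤ 1;
- 1+4r−2r² for t = 1+2r, 0 ≤ r ≤ 1;
- 3(4−t)² for 3 ≤ t ≤ 4.

These bounds integrate to 6. So they are equalities, the body is Δ, and its part t ≥ 3 is a cone with apex the initial monomial of c₁₀. Consequently, if M(t) is the moment of a coordinate eᵢ on Δₜ, then

$$6b_i=\tfrac1{12}+2\int_0^1M(1+2r)\,dr+\tfrac14\big(M(3)+e_i(\text{apex})\big). \tag{4}$$

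For transverse Π, choose u, y, w so that Π∩C consists of the coordinate points. Otherwise take (u,y,w) = (x₁,x₂,x₄). Complete the order by minimizing e_y and then e_w.

At a simple point, the valuation ideals of ν are generated by monomials in two linear forms. If it is the i-th coordinate point, (3) therefore gives eᵢ ≤ 1+eⱼ on Δ for some j ≠ i. At the double point, (3) gives

$$e_y/2+2e_w\ge t-1, \tag{5}$$

which implies e_u ≤ 1+e_w.

Suppose eᵢ ≤ 1+eⱼ. This removes from the triangle of size t a corner of area 2r², on which eᵢ has mean 1+r. Using eᵢ ≤ r+(eᵢ−r)₊, we get

$$M\le r(1+4r-2r^2)+\tfrac13(1+r)^3-2r^2.$$

The apex is a lattice point with t = 4, so it has eᵢ ≤ 2. Formula (4) gives 6bᵢ ≤ 16/3.

Only b_y in the tangent case remains. By (5), the part e_y ≥ r of Δₜ lies in a triangle of base 1+r/4 and height (4/3)(1+r/4). Hence

$$M\le r(1+4r-2r^2)+\tfrac{16}{27}(1+r/4)^3.$$

Modulo y² we have c₁₀ = (γ²−1)u²w²+2γϵuyw². At the simple point, c₉ plays the role of c₆, so its linear part (γ−1)u+ϵy is nonzero. Thus the apex has e_y ≤ 1, and

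$$6b_y\le\tfrac1{12}+\tfrac{35}8+\tfrac14\big(\tfrac{449}{108}+1\big)<6.$$

Lemma 1(a) applies.

### 5.4. L = {x₃=x₄=0}, or Π = {x₃=0} and γ = −1

Modulo q₆, c₇,…,c₁₀, the equations are

$$f_1=x_3+\alpha_1q_4+h_1,\qquad f_2=\alpha_2q_4+h_2,\qquad h_i\in\langle x_4,\zeta,q_5,c_6\rangle .$$

Put u = x₁ and y = x₂. Put w = ζ in the line case and w = x₄ in the plane case. We first use the weights (0,1,2).

On X the functions x₃, x₄, ζ have weight at least 2. Denote parts of weight 2 by bars, so that $\bar\eta=\bar\zeta-2u\bar x_4$. The leading parts of the other coordinates are

$$q_4\sim u\bar x_3-y^2,\quad q_5\sim u\bar x_4,\quad c_6\sim u\bar\zeta,\quad q_6\sim y\bar x_4,\quad c_7\sim y\bar\zeta,$$

$$c_8\sim\bar x_3\bar\eta+2y^2\bar x_4,\quad c_9\sim\bar x_4\bar\eta,\quad c_{10}\sim\bar\zeta\bar\eta .$$

**(a) α₂ = 0.** By (2) this is the line case. The second equation gives $\varphi\bar x_4+\psi w=0$, where φ, ψ are polynomials in u of degree at most 1 and φ(0) ≠ 0. They are linearly independent by (T).

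Minimize next e_w and then e_u. Linear combinations of the leading parts give the initial monomials

$$1,\ u,\ y,\ y^2,\ w,\ uw,\ u^2w,\ yw,\ uyw,\ w^2,\ uw^2 .$$

The coefficient of y²w in c₈ is a unit times α₁φ−2ψ ≠ 0. So we also get y²w or uy²w.

With uy²w, these points span a polytope of volume 18, whose barycenter is (2/3, 2/3, 31/36).

With y²w, the faces e_u = 0 and e_y = 0 have area at least 6. Apply Lemma 2 to θ = e_w, c = 1 and P = conv(1, u, y², w, u²w, y²w). The slice of P at height s has area 2(1+2s−s²). So V = 10, I = 9/2 and σ = 4, and

$$b_w\le 35/36. \tag{6}$$

In both cases Lemma 1(a) applies.

**(b) α₂ ≠ 0.** We may assume α₁ = 0 and α₂ = 1. Let q be the component of h₂ in ⟨x₄,ζ⟩. Then q, w is a basis of that space, and

$$y^2=\bar h_2-u\bar h_1=\varphi(u)\bar q+\psi(u)w,\qquad\varphi(0)=1,\quad\psi(0)=0.$$

By (T), φ and ψ have no common zero as binary quadrics. So ψ ≠ 0, and k = ord₀ψ is 1 or 2. In the plane case h₂ ∈ ⟨ζ,c₆⟩ and h₁ has no x₄ term, so k = 2.

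Use (2,k,0) as the second weight. The initial form of q is g = y²−λuᵏw with λ ≠ 0. We obtain the initial forms

$$1,\ u,\ y,\ w,\ uw,\ yw,\ g,\ ug,\ yg .$$

In the line case we also obtain w² and wg. In the plane case, c₉ and c₈ give uw² and w(y²+μu²w) for some μ.

We check Lemma 1(b). The faces e_u = 0, e_y = 0, e_w = 0 of Δ have areas at least 7, 3, 5 in the line case, and at least 5, 3, 5 in the plane case. The face e_y = 0 of Δ′ has area at least 5. This gives the first four inequalities.

For k = 1 we are in the line case, so 2b_u+b_y ≤ 9/7+3/2 < 3.

The remaining inequalities follow from Lemma 2 with the following data.

| Case | θ | c | Vertices of P | V | I ≥ | σ | θ(b) |
|---|---|---|---|---|---|---|---|
| all | e_y+2e_w | 2 | 1, u, y², uy², w, uw | 6 | 4 | 2 | ≤ 25/9 |
| line, k=2 | e_u+e_y | 1 | 1, w², u, uw, y, yw^{3/2} | 9/2 | 1 | 5/2 | < 2 |
| plane | e_u+e_y | 1 | 1, w, u, uw², y, yw | 4 | 1 | 3 | < 2 |

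Here yw^{3/2} is the midpoint of w² and y²w.

### 5.5. Π = {x₄=0} and β ≠ 0

Put (u,y,w) = (x₁,x₂,x₃) and q = uw−y². Use the weights (1,1,1) and then (0,1,2). Up to scalars, the initial forms of c₆, c₉, c₁₀ are uq, w³, q².

So Δ contains conv(1, u, uy², y⁴, w³), which has volume 18. Hence b = (1/3, 7/6, 3/4). The face e_y = 0 of Δ′ contains 1, u, u²w, w³, so it has area at least 7. Lemma 1(b) applies with k = 1.

### 5.6. Π = {x₄=0} and β = 0

Keep u, y, w, q as in 5.5. By (2), γ ≠ −1. The equation f₁ must involve q₄. Otherwise df₁ and df₂ would lie in 𝒪(1)², and their determinant would have a zero. After rescaling by T, the cocharacter ρ specializes X to

$$X_0=\Omega\cap\{z=\gamma q_5\}\cap\{x_4=q_4\}.$$

**X₀ is integral.** At [x₁], the tangent space of Ω is spanned by the coordinate directions 1, x₂, q₄, c₆ and the Cartan direction ζ = 0. At [c₉] it is spanned by the directions x₄, q₆, c₈, c₁₀ and the same Cartan direction.

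So the intersection is transverse at o, [x₁] and [c₉], and q₆, c₈, c₁₀ are local coordinates on X₀ at [c₉]. Also [x₄] ∉ X₀. The non-transverse locus is ρ-invariant and contains at most two fixed points, so its dimension is at most 1. Being a connected complete intersection in Ω, X₀ is normal and integral.

Its coordinate ring is therefore the algebra of initial forms of X for the weights (1,2,3). On ℂ³ ⊂ X₀ we have

$$q_5=uq-yw,\qquad q_6=yq-w^2,\qquad c_6=(\gamma+1)uq_5-2yq,$$

$$c_8=(\gamma-1)wq_5+2yq_6,\qquad c_9=(\gamma-1)qq_5+2wq_6,\qquad c_{10}=(\gamma^2-1)q_5^2+4qq_6 .$$

**Reduction to orbits.** The fourfold {z=γq₅} is τ-invariant, so the mean ρ-weight of its sections is 5 per degree. Cutting it by a section of weight 4 gives a mean weight S on X₀ with 5·5 = 4S+4. So the weighted blow-up of o has S = 21/4, while A = 6.

Apply the Abban–Zhuang adjunction theorem [AZ1, Theorem 3.2] to this blow-up. It gives

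$$\delta_o(X)\ge\min\{8/7,\ \inf_v A(v)/S(v)\},$$

where v runs over the ρ-invariant divisorial valuations of X₀ whose center contains a point p ∈ ℂ³∖{0}.

We use the proof of Lemma 1(a) with homogeneous bases. It suffices to find, for each p, an order for which the two barycenter coordinates transverse to the orbit are at most 35/36. All orders below begin with the ρ-weight.

**The y-axis.** The sections 1, u, w, c₁₀ give 1, u, w, y⁵. Both relevant faces have area at least 5.

**The w-axis.** Minimize e_u+e_y next. The sections c₈, c₉, c₁₀ give yw², w³, uw³. Together with 1, u, y, these give faces of area at least 5 and 6.

**The u-axis.** Use the transverse coordinates y, q, so that w = (q+y²)/u. Minimize e_y+2e_q and then e_q. We obtain

$$1,\ u,\ u^{-1}y^2,\ q,\ u^2q,\ y^2q .$$

Their convex hull has the same slice areas as the polytope used for (6), so b_q ≤ 35/36.

If γ ≠ 1, then c₉ and c₁₀ give uq² and u²q². The face e_y = 0 then has area at least 6.

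If γ = 1, they give u⁻¹y³q and yq². The parts of the hull below and above e_q = 1 have volumes 12 and 6, so the hull is the whole body. Their e_y-moments are 21/2 and 6, so b_y = 11/12.

**All other orbits.** These have trivial stabilizer. The limit of the orbit at infinity is [c_N] with N ∈ {6,9,10}, and c_N(p) ≠ 0. Choose g from the following table. The last column lists sections that do not vanish identically on the component of {g=0} through p.

| Case | g | Nonvanishing sections |
|---|---|---|
| N = 6 | q₆ | 1, u, y, w, q, q₅, c₆ |
| N = 9 | c₁₀ | 1, u, y, w, q₆, c₈, c₉ |
| N = 10, u(p) = 0 | u | 1, y, w, q, q₅, q₆, c₁₀ |
| N = 10, u(p) ≠ 0 | y−λu², λ = y(p)/u(p)² | 1, u, w, q, q₅, q₆, c₁₀ |

In each case g(p) = 0 and dg(p) ≠ 0. For N = 6, the irreducible surface q₆ = 0 is singular only along the u-axis. For N = 9, c₁₀ is a local coordinate at the limit point.

Use the flag given by g = 0 and [p] in ℙ(1,2,3). The first face has area at least the degree of the corresponding surface in X₀. That surface carries seven nonzero sections of distinct weights. So it spans at least ℙ⁶ and has degree at least 5.

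The second face contains the exponents of 1, c_N and g. Its area is at least N ≥ 6 in the first three rows. In the last row g is a section of 2H, and the area is at least N/2 = 5. By Lemma 2, both barycenter coordinates are at most 9/10.

Thus δₒ(X) > 1 in every case, and Theorem A follows. ∎

## References

- [A+] C. Araujo et al., *The Calabi problem for Fano threefolds*, LMS Lecture Note Series 485, 2023.
- [AZ1] H. Abban, Z. Zhuang, *K-stability of Fano varieties via admissible flags*, Forum Math. Pi 10 (2022).
- [AZ2] H. Abban, Z. Zhuang, *Seshadri constants and K-stability of Fano manifolds*, arXiv:2101.09246.
- [BKM] A. Bayer, A. Kuznetsov, E. Macrì, *Mukai models of Fano varieties*, arXiv:2501.16157.
- [BLX] H. Blum, Y. Liu, C. Xu, *Openness of K-semistability for Fano varieties*, Duke Math. J. 171 (2022).
- [CFST] L. Campo, K. Fujita, T. Sano, L. Tasin, *K-stability of Fano weighted hypersurfaces via plt flags and convex geometry*, arXiv:2601.02974.
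- [Fu] K. Fujita, *A valuative criterion for uniform K-stability of ℚ-Fano varieties*, J. Reine Angew. Math. 751 (2019).
- [IP] V. Iskovskikh, Yu. Prokhorov, *Fano varieties*, Encyclopaedia Math. Sci. 47, 1999.
- [Li] C. Li, *K-semistability is equivariant volume minimization*, Duke Math. J. 166 (2017).
- [LM] J. M. Landsberg, L. Manivel, *Construction and classification of complex simple Lie algebras via projective geometry*, Selecta Math. 8 (2002).
- [Mu] S. Mukai, *Biregular classification of Fano 3-folds and Fano manifolds of coindex 3*, Proc. Natl. Acad. Sci. USA 86 (1989).
- [PZ] Yu. Prokhorov, M. Zaidenberg, *Fano–Mukai fourfolds of genus 10 as compactifications of ℂ⁴*, arXiv:1706.04926.
- [XZ] C. Xu, Z. Zhuang, *Open problems in K-stability of Fano varieties*, arXiv:2601.15576.
- [Za] M. Zaidenberg, *Central Weyl involutions on Fano–Mukai fourfolds of genus 10*, arXiv preprint, 2022.
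- [Zh] Z. Zhuang, *Optimal destabilizing centers and equivariant K-stability*, Invent. Math. 226 (2021).
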